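# Model-Robust Regression in Proportional Dimension: The Efficiency Bound via the Hadamard Operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** In fixed dimension, least squares with the sandwich variance gives valid and efficient inference for a regression coefficient, even if the noise is heteroskedastic and the linear model is false. We find what replaces this theory when the dimension $p$ is proportional to the sample size $n$. The answer is governed by the *Hadamard operator* $\mathcal H$, whose kernel is the squared inner product of two whitened covariate vectors. At every well-conditioned sub-Gaussian design with $\|\mathcal H\|/n$ bounded below one, we determine the local asymptotic minimax risk exactly. It is a sandwich variance with the resolvent $(I-\mathcal H/n)^{-1}$ inserted. We construct an estimator that attains it, along with asymptotically exact confidence intervals. Once $\|\mathcal H\|$ reaches $n$, and the noise is nondegenerate, some coefficient cannot be estimated at the root-$n$ rate by any method. This can happen when $p$ is a small fraction of $n$. The lower bound uses mixtures of nearby distributions that form an exact exponential family.

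## 1 Introduction

Regression coefficients are often reported without any belief that the regression function is linear. This paper asks how accurately they can then be estimated when there are many covariates.

### 1.1 Linear regression without a linear model

We observe $n$ independent copies of $z=(x,y)\in\mathbb R^p\times\mathbb R$, with law $P$. Let
$$\Gamma=\mathbb E\,xx^\top,\qquad \beta=\Gamma^{-1}\mathbb E\,xy,\qquad \varepsilon=y-x^\top\beta .$$
Then $\mathbb E\,x\varepsilon=0$, but the conditional mean and variance of $\varepsilon$ may depend on $x$ in any way. The target is a contrast $\theta=\theta(P)=w^\top\beta$, where $w$ is a known unit vector. We write $a=w^\top\Gamma^{-1}x$.

For fixed $p$, least squares is asymptotically normal with the sandwich variance $\mathbb E\,a^2\varepsilon^2$. This variance can be estimated consistently (White, 1980a,b), and it is the efficiency bound (Chamberlain, 1987). One procedure thus protects against both heteroskedasticity and nonlinearity.

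When $p$ is proportional to $n$, the usual sandwich estimator is biased. Dobriban, Su, Yang and Zhang (2018) remove this bias with the Hadamard estimator, which inverts the entrywise square of the residual projection matrix. They obtain valid inference for random designs with $p/n<1/2$, and they list nonlinear models among the open directions. Their analysis assumes $\mathbb E[\varepsilon\mid x]=0$. Without that assumption, least squares can itself have a bias of order $p/n$ (Mammen, 1993; Chang et al., 2023), which no standard error can repair.

We answer three questions in this regime. What is the smallest variance attainable near a given law $P$ (Theorem 1)? For which laws is root-$n$ estimation possible at all (Theorem 2)? Can the optimal variance be attained and estimated (Theorem 3)? Section 3 analyzes the estimator, and Section 4 proves the lower bounds.

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the $L^q$ norm. The inner product of $L^2(P)$ is $\langle\cdot,\cdot\rangle$. Let $[j]=\{1,\dots,j\}$, $(n)_j=n!/(n-j)!$ and $\tilde x=\Gamma^{-1/2}x$. For a function $F$ of $j$ observations, $\mathbb U[F]$ is its average over all ordered $j$-tuples of distinct sample indices. The objects $p,P,w$ may depend on $n$. The constants $c,C>0$ depend only on $K$ and $\rho$ below, and on any subscripts.

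## 2 Main Results

### 2.1 The Hadamard operator

We use two conditions, for a fixed $K\ge1$.

- **(A)** $\|v^\top z\|_8\le K|v|$ for all $v\in\mathbb R^{p+1}$, and $\Gamma\succeq I/K$.
- **(B)** $\mathbb E\exp\{(v^\top x)^2/K^2\}\le2$ for all unit vectors $v$.

Condition (B) is needed only for the lower bounds. The covariates may be dependent or discrete, and may include an intercept.

With $z'$ an independent copy of $z$, define the *Hadamard operator* on $L^2(P)$ and the *effective dimension* by
$$(\mathcal Hf)(z)=\mathbb E\big[(\tilde x^\top\tilde x')^2f(z')\mid z\big],\qquad p_*=\|\mathcal H\|.$$
The operator $\mathcal H/n$ is a population analogue of the entrywise square of the hat matrix. If $M_f=\mathbb E[f\,\tilde x\tilde x^\top]$, then $\langle f,\mathcal Hg\rangle=\operatorname{tr}(M_fM_g)$. Hence $\mathcal H$ is positive semidefinite and has finite rank, and
$$p_*=\sup_{\|M\|_{\rm Fr}=1}\mathbb E(\tilde x^\top M\tilde x)^2 .$$
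Taking $M=I/\sqrt p$ gives $p_*\ge p$. Diagonalizing a symmetric $M$ and using (A) gives $p_*\le Cp$.

Fix $\rho\in(0,1)$, and let $\mathcal P_n(K,\rho)$ be the set of laws that satisfy (A) and $p_*\le\rho n$. For such laws, define
$$\boxed{\ \sigma_n^2=\Big\langle a^2,\big(I-\tfrac1n\mathcal H\big)^{-1}\varepsilon^2\Big\rangle+\Big\langle a\varepsilon,\tfrac1n\mathcal H\big(I-\tfrac1n\mathcal H\big)^{-1}a\varepsilon\Big\rangle\ }\tag{1}$$
Equivalently, $\sigma_n^2=\sum_{j\ge1}v_j$, where $v_1=\mathbb E\,a^2\varepsilon^2$ is the sandwich variance and
$$v_j=n^{1-j}\big\{\langle a^2,\mathcal H^{j-1}\varepsilon^2\rangle+\langle a\varepsilon,\mathcal H^{j-1}a\varepsilon\rangle\big\},\qquad j\ge2 .$$
Since $\mathcal H$ has a nonnegative kernel and is positive semidefinite, $0\le v_j\le C\rho^j$. The second term of (1) vanishes when the linear model is correct.

### 2.2 The efficiency bound

Let $\mathcal N_\eta$ be the set of laws $Q$ with $dQ/dP\le1+\eta$ and an invertible second moment matrix $\Gamma_Q$. All of them are within total variation distance $\eta$ of $P$. The local minimax risk is
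$$R_n(\eta)=\inf_T\ \sup_{Q\in\mathcal N_\eta}\ n\,\mathbb E_Q\{T-\theta(Q)\}^2 .$$
The infimum is over all estimators, including those that know $P$.

**Theorem 1 (Efficiency bound).** *Let $P=P_n\in\mathcal P_n(K,\rho)$ satisfy (B).*

*(a) For every $\eta>0$, $\liminf_n\{R_n(\eta)-\sigma_n^2\}\ge0$. Moreover,*
$$\lim_{\eta\downarrow0}\ \limsup_{n\to\infty}\ |R_n(\eta)-\sigma_n^2|=0 .$$

*(b) If $\liminf\sigma_n>0$, then for every $\eta>0$,*
$$\liminf_{n\to\infty}\ \inf_T\sup_{Q\in\mathcal N_\eta}Q^n\Big(|T-\theta(Q)|\ge\frac{\sigma_n}{3\sqrt n}\Big)\ge\frac15 .$$

This is a counterpart of the local asymptotic minimax theorem (Hájek, 1972) for proportional dimension. It holds at each law separately. When $p=o(n)$, it reduces to the sandwich bound.

### 2.3 The phase transition

The resolvent in (1) diverges as $p_*$ approaches $n$. This divergence marks the limit of root-$n$ estimation.

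**Theorem 2 (Threshold).** *Let $P=P_n$ satisfy (A), (B) and $\mathbb E[\varepsilon^2\mid x]\ge1/K$, and let $p=O(n)$.*

*(a) If $\limsup p_*/n<1$, then for all small $\eta$, $R_n(\eta)$ is bounded for every contrast.*

*(b) If $\liminf p_*/n\ge1$, then there are coordinates $l=l_n$ such that, for all $\eta>0$ and $B>0$,*
$$\liminf_{n\to\infty}\ \inf_T\sup_{Q\in\mathcal N_\eta}Q^n\big(|T-\beta_l(Q)|\ge B/\sqrt n\big)\ge\tfrac15 .$$

### 2.4 An efficient estimator and its variance

Let $L=\lceil C_0\log n\rceil$, where $C_0=C_0(K,\rho)$ is large enough. Given $L$ observations in order, set $b_0=0$ and
$$b_l=b_{l-1}+K^{-2}x_l\,(y_l-x_l^\top b_{l-1}),\qquad h(z_1,\dots,z_L)=w^\top b_L .$$
This is a short run of stochastic gradient descent. Its step is far too large for one run to be stable, so we average over all runs:
$$\hat\theta=\mathbb U[h],\qquad \hat V=\hat\theta^{\,2}-\mathbb U[h\otimes h].$$
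Here $h\otimes h$ is the product of two copies of $h$ on disjoint sets of observations. Thus $\mathbb E\hat V=\operatorname{Var}\hat\theta$ exactly.

**Theorem 3 (Inference).** *Uniformly over $\mathcal P_n(K,\rho)$:*

*(a) $|\mathbb E\hat\theta-\theta|\le Cn^{-2}$ and $n\,\mathbb E(\hat\theta-\theta)^2-\sigma_n^2\to0$.*

*(b) $\mathbb E|n\hat V-\sigma_n^2|\to0$. If $\sigma_n^2\ge1/K$, then $(\hat\theta-\theta)/\hat V^{1/2}\Rightarrow\mathcal N(0,1)$.*

*(c) A randomized algorithm computes $\hat\theta$ and $\hat V$ to within $O_P(n^{-3/2})$, using $n^{C}$ arithmetic operations.*

In (b), $\hat V>0$ with probability tending to one. The usual Wald interval therefore has asymptotically exact coverage.

### 2.5 Examples

**Independent entries.** If $\tilde x$ has independent centered entries, then $p_*=p+O(1)$. This is the random design of Dobriban et al. (2018). When $\Gamma$ is well conditioned, Theorem 3 covers every ratio $p/n\to\gamma<1$, with arbitrary nonlinearity and heteroskedasticity subject to (A).

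**Scale mixtures.** Let $\tilde x=rg$, where $g\sim\mathcal N(0,I_p)$ is independent of the bounded scalar $r$, and $\mathbb E r^2=1$. Let $\varepsilon$ be independent of $x$, with mean zero and variance $\sigma_\varepsilon^2$. Then $p_*=(p+2)\mathbb Er^4$, $\mathcal H1=|\tilde x|^2$ and $\mathcal H|\tilde x|^2=p_*|\tilde x|^2$. Hence
$$\sigma_n^2=\frac{\sigma_\varepsilon^2\,w^\top\Gamma^{-1}w}{1-(p+2)\mathbb Er^4/n}.$$
For $r\equiv1$, this is asymptotically the variance of least squares, so robustness costs nothing.

Now let $r^2$ equal $7$ with probability $1/13$, and $1/2$ otherwise. Then $\mathbb Er^4=4$. At $p/n=1/4$, least squares is root-$n$ consistent as long as the model is linear. Yet by Theorem 2, no estimator keeps this rate over the laws in $\mathcal N_\eta$, however small $\eta$ is.

### 2.6 Some related work

Cattaneo, Jansson and Newey (2018), Kline, Saggio and Sølvsten (2020) and Jochmans (2022) allow $p$ proportional to $n$. They require the linear model to be correct, or its approximation error to vanish. Under general misspecification, Kuchibhotla, Rinaldo and Wasserman (2020) justify least squares for $p=o(n^{1/2})$. Chang, Kuchibhotla and Rinaldo (2023) reach $p=o(n^{2/3})$ by a bias correction, and suggest higher-order corrections. Lu (2026) studies minimax rates for contrasts in dense linear models with $p/n\to\gamma>1$.

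The kernels in our expansion of $\hat\theta$ are the higher-order influence functions of Robins et al. (2008). Liu, Mukherjee, Newey and Robins (2017) develop versions with an estimated Gram matrix of dimension $o(n)$; see also Liu, Li, Gu and Liu (2026). Kong and Valiant (2018) use related polynomial statistics. The quantity $p_*$ is related to the step-size limit for least-mean-squares algorithms (Défossez and Bach, 2015). We know of no earlier result that identifies the minimax variance, or the threshold, at a general law with $p$ proportional to $n$.

The series $\sum_jv_j$ resembles the bounds of Bhattacharyya (1946), but Theorem 1 needs no unbiasedness. Mixture priors are a standard tool for higher-order lower bounds (Robins et al., 2009). The construction in Section 4 is designed to give the exact constant.

## 3 Rate of Convergence

In this section $P\in\mathcal P_n(K,\rho)$, so $p\le n$, and $n$ is large. We put $\rho_1=(1+\rho)/2$. The lemmas are proved in the Appendix.

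### 3.1 Chains

A *link* is a factor $\tilde x_i^\top G\tilde x_l$, where $i\ne l$ and $G$ is a complex matrix with $\|G\|\le1$. An *end function* is a factor $f(z_i)$ with $\|f\|_8\le1$. A *chain* of length $j$ is a product
$$f(z_1)\,(\tilde x_1^\top G_1\tilde x_2)\cdots(\tilde x_{j-1}^\top G_{j-1}\tilde x_j)\,g(z_j).$$
Other norms are handled by scaling. The basic example, up to a bounded factor, is
$$\chi_j=a(z_1)\,(\tilde x_1^\top\tilde x_2)\cdots(\tilde x_{j-1}^\top\tilde x_j)\,\varepsilon(z_j).$$

Let $\mathbb E_i$ integrate out $z_i$, and write $F^\circ=\prod_i(I-\mathbb E_i)F$, where the product is over the arguments of $F$. A kernel is *degenerate* if each $\mathbb E_i$ annihilates it. U-statistics with degenerate kernels of different orders are orthogonal.

We call $\Psi(z_i,z_l)$ a *double link* if $|\Psi|\le|\tilde x_i|^2|\tilde x_l|^2/n$. It counts as two links.

**Lemma 1 (Products of links).** *Let $F$ be a product of $N$ factors, of which $\ell$ are links and the rest are end functions. Suppose that each index appears in at most eight factors. Then $\mathbb E|F|\le C^Nn^{\ell/2}$.*

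*Suppose also that $\tau$ ordinary links have disjoint endpoints, that each of these endpoints appears in at most four factors, and that no other factor involves two of them. Then $|\mathbb EF|\le C^Nn^{(\ell-\tau)/2}$.*

The variance of a U-statistic of order $j$ is a sum over $j!$ permutations. The next lemma shows that only the permutations that preserve all links matter. It is the source of the sharp threshold.

**Lemma 2 (Permuted chains).** *Let $F$ be a product of $m\in\{1,2\}$ chains in disjoint variables, with $j\le\log^2n$ variables in total. Let $F^\pi$ be $F$ with its variables permuted by $\pi$. Then*
$$\sum_\pi|\mathbb EF\overline{F^\pi}|\le Cj^m\rho^jn^{j-m},\qquad \mathbb E|\mathbb U[F^\circ]|^2\le Cj^m\rho^jn^{-m}.$$
*The permutations for which $F$ and $F^\pi$ do not link the same pairs contribute at most $Cj^{m+1}\rho^jn^{j-m-1/25}$ to the sum.*

Define
$$k_j=(-1)^{j-1}\chi_j^\circ=\sum_{S\subset[j-1]}(-1)^{|S|}\chi_{|S|+1}(z_S,z_j),\tag{2}$$
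where the variables in $z_S$ keep their order.

**Lemma 3 (Expansion).** *Let $\mu=\mathbb Eh$. Then $|\mu-\theta|\le Cn^{-2}$ and*
$$\hat\theta=\mu+\sum_{j=1}^L\mathbb U[k_j+r_j].$$
*Here $r_j$ is $n^{-2}(\rho_1/\rho)^{j/2}$ times an integral of kernels $F^\circ$, where the $F$ are chains of length $j$, against a complex measure of total variation at most $C$. The same identity holds when $\mathbb U$ averages over any set of at least $L$ observations.*

Lemmas 2 and 3 give, for $j,l\le L$,
$$\mathbb E\,\mathbb U[k_j]^2\le\frac{Cj\rho_1^j}{n},\qquad \mathbb E\,\mathbb U[k_j\otimes k_l]^2\le\frac{C(j+l)^2\rho_1^{j+l}}{n^2}.\tag{3}$$
If a kernel $k$ is replaced by $r$, these bounds gain a factor $n^{-4}$.

Call four tuples of indices *connected* if they cannot be split into two nonempty groups that have no index in common.

**Lemma 4 (Fixed orders).** *For fixed orders, the following hold.*

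*(a) $n\,\mathbb E\,\mathbb U[k_j]^2=v_j+o(1)$.*

*(b) Summing over connected quadruples of tuples,*
$$\frac{n^2}{\prod_{i\le4}(n)_{j_i}}\sum\big|\mathbb E\,k_{j_1}(s_1)\cdots k_{j_4}(s_4)\big|=O(n^{-1/2}).$$

*(c) If $\phi(s,s')$ is bounded, deterministic and zero for disjoint tuples, then*
$$\operatorname{Var}\Big\{\frac n{(n)_j(n)_l}\sum_{s,s'}\phi(s,s')k_j(s)k_l(s')\Big\}\to0 .$$

Theorem 3(a) now follows from Lemma 3, orthogonality, Lemma 4(a) and the summable bound (3).

### 3.2 Asymptotic normality

We prove Theorem 3(b). By (3), the orders above $J$ contribute little to $\sqrt n(\hat\theta-\theta)$ in $L^2$, uniformly in $n$, once $J$ is large. So we fix $J$ and consider $W=\sqrt n\sum_{j\le J}\mathbb U[k_j]$. We use a version of Stein's method, in the spirit of Chatterjee (2008).

Let $\Delta_i$ be the part of $W$ that comes from tuples containing $i$. Let $\Delta_i'$ be the same sum with its terms of order $j$ divided by $j$. Then $W=\sum_i\Delta_i'$ and $\mathbb E_i\Delta_i'=0$, and $W-\Delta_i$ does not depend on $z_i$. Therefore
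$$\mathbb E\,We^{\mathrm iuW}=\sum_i\mathbb E\,\Delta_i'\big(e^{\mathrm iuW}-e^{\mathrm iu(W-\Delta_i)}\big)=\mathrm iu\,\mathbb E\Big[e^{\mathrm iuW}\sum_i\Delta_i'\Delta_i\Big]+O\Big(u^2\sum_i\mathbb E|\Delta_i'|\Delta_i^2\Big).$$
We have $\sum_i\mathbb E\Delta_i'^2\le\mathbb EW^2\le C$. Also $\sum_i\mathbb E\Delta_i^4\to0$, by Lemma 4(b). By Cauchy–Schwarz, the error term vanishes.

The sum $\sum_i\Delta_i'\Delta_i$ has mean $\mathbb EW^2$, and its variance vanishes by Lemma 4(c). So the characteristic function $\psi$ of $W$ satisfies $\psi'(u)=-u\,\psi(u)\,\mathbb EW^2+o(1)$, locally uniformly. Hence $\psi(u)=\exp(-u^2\mathbb EW^2/2)+o(1)$. Letting $J\to\infty$ gives the normal approximation with variance $\sigma_n^2$.

For $\hat V$, write $\bar k_j=k_j+r_j$. Apply Lemma 3 to each of the two disjoint $L$-sets in $\mathbb U[h\otimes h]$. The terms containing $\mu$ cancel, and
$$\hat V=\sum_{j,l\le L}\big\{\mathbb U[\bar k_j]\,\mathbb U[\bar k_l]-\mathbb U[\bar k_j\otimes\bar k_l]\big\}.$$
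By (3), $n$ times the $(j,l)$ term has $L^1$ norm at most $C(j+l)\rho_1^{(j+l)/2}$, and the kernels $r_j$ are negligible. It thus suffices to treat fixed $j,l$.

Split $n\,\mathbb U[k_j]\mathbb U[k_l]$ into disjoint and intersecting pairs of tuples. The disjoint part is $\{1+O(1/n)\}\,n\,\mathbb U[k_j\otimes k_l]$. The intersecting part has mean $1\{j=l\}v_j+o(1)$, and its variance vanishes by Lemma 4(c). Hence $\mathbb E|n\hat V-\sigma_n^2|\to0$, and Slutsky's theorem finishes the proof. ∎

## 4 Least Favorable Mixtures

We construct mixtures of laws near $P$ that form a one-parameter exponential family, with sufficient statistic close to a multiple of $\hat\theta$. The Cramér–Rao inequality is then nearly an equality for $\hat\theta$.

In this section $\hat\theta$ is tuned for $\mathcal P_n(2K,\rho_1)$. The quantities $a,\varepsilon,\tilde x,\chi_k,\sigma_n$ always refer to $P$.

### 4.1 Two lemmas

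Attach to each observation an independent label $\mathsf c$, uniform on $\{0,\dots,M-1\}$, and let $\bar P$ be the law of $(z,\mathsf c)$. Let $\omega_k$ be the indicator that $k$ labels are distinct and nonzero. Define
$$Y=\sum_{k=1}^J(-1)^{k-1}\binom Jk\,\mathbb U[\omega_k\chi_k].$$
By (2), this would equal $\sum_{j\le J}\mathbb U[k_j]$ if the indicators were omitted.

**Lemma 5 (Stability).** *For every $\nu>0$, there are $J$, $M$ and $\eta_0>0$ such that the following holds for large $n$. If $d\bar Q/d\bar P\le1+\eta_0$, then the $z$-marginal $Q$ of $\bar Q$ lies in $\mathcal P_n(2K,\rho_1)$, and*
$$|n\operatorname{Var}_Q\hat\theta-\sigma_n^2|\le\nu,\qquad n\operatorname{Var}_{\bar Q}(\hat\theta-Y)\le\nu^2 .$$

Together with the bias bound in Theorem 3(a), this proves the upper bound on $R_n(\eta)$ in Theorem 1(a).

**Lemma 6 (Remainder).** *Let $(b_i,a_i,e_i)$, $i\in[n]$, be i.i.d. Suppose that $b_i$ has dimension at most $K'n$ and satisfies (B) with constant $K'$, and that $\|a_i\|_8,\|e_i\|_8\le K'$. Let $B$ have rows $b_i^\top$, and put $S=BB^\top/n$, $\mathbf a=(a_i)$ and $\mathbf e=(e_i)$. Then for $k\ge1$ and $0<t\le1$,*
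$$\operatorname{Var}\{\mathbf a^\top S^k(I+tS)^{-1}\mathbf e\}\le C_{k,K'}\,n .$$

### 4.2 Proof of the lower bounds in Theorem 1

Fix $\eta>0$ and $\nu\in(0,1)$. Take $J,M$ and $\eta_0\le\eta$ from Lemma 5. We use two more constants: a small $t\le\nu/(4M)$, and a scale $\lambda>0$. The parameter of the family is $\delta\in[-1,1]$.

**Step 1: The perturbed laws.** Consider all pairs $G=(\mathbf c,s)$, where $s=\pm1$ and $\mathbf c=(c_1,\dots,c_k)$ is a sequence of $k\le J$ distinct nonzero labels. To each pair we assign a hidden vector $\xi_G\in(\mathbb R^p)^{k-1}$.

Define $b_G(z,\mathsf c)\in(\mathbb R^p)^{k-1}$ as follows. If $\mathsf c=c_l$, it equals $\tilde x$ in blocks $l-1$ and $l$, whenever those blocks exist, and it is zero in the other blocks. If $\mathsf c$ does not occur in $\mathbf c$, then $b_G=0$. Put
$$u_G=a\,1\{\mathsf c=c_1\}+s\,\varepsilon\,1\{\mathsf c=c_k\},\qquad \alpha_G=\sqrt{A_k(1-s\delta)},$$
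$$A_k=\frac{\lambda\sqrt n}2\binom Jk\frac{t^{1-k}\,n^{k-1}}{(n)_k}=O(n^{-1/2}).$$
For $\xi=(\xi_G)_G$, define
$$\mathcal E=\tfrac12\sum_G(b_G^\top\xi_G+\alpha_Gu_G)^2,\qquad Z(\xi,\delta)=\mathbb E_{\bar P}\,e^{-\mathcal E},\qquad d\bar Q_{\xi,\delta}=\frac{e^{-\mathcal E}}{Z(\xi,\delta)}\,d\bar P .$$
Since $\mathcal E=0$ on the label $0$, we have $1/M\le Z\le1$. So the density of $\bar Q_{\xi,\delta}$ is always at most $M$.

Draw $\xi$ from the prior
$$\Pi_\delta(d\xi)\propto Z(\xi,\delta)^n\exp\{-n|\xi|^2/(2t)\}\,d\xi,$$
and then draw $n$ independent observations from $\bar Q_{\xi,\delta}$. We write $\mathbb E_\delta$ for expectation in this experiment.

The prior has density at most $M^n$ with respect to $\mathcal N(0,(t/n)I)$, in dimension at most $C_{J,M}n$. A chi-squared tail bound shows that $|\xi|^2\le C'_{J,M}t$ with probability at least $1-e^{-n}$. Call such $\xi$ *good*. For good $\xi$,
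$$Z\ge1-\mathbb E_{\bar P}\mathcal E\ge1-C_{J,M}t-o(1).$$
We take $t$ so small that $d\bar Q_{\xi,\delta}/d\bar P\le1+\eta_0$ for all good $\xi$ and large $n$.

The other values of $\xi$ are negligible in all moments used below. Indeed, $h$ is a sum of at most $2^L$ scaled chains. By Lemma 1 and the density bound, $\mathbb E[\hat\theta^2\mid\xi]\le(CMn)^L=e^{o(n)}$ for every $\xi$. The same holds for $Y$.

**Step 2: The mixture is an exponential family.** The factor $Z^n$ in the prior cancels the normalizing constant of the likelihood. The integral over $\xi$ is therefore Gaussian.

Let $B_{\mathbf c}$ be the matrix whose rows are the $n$ vectors $b_G^\top$; it does not depend on $s$. Put $S_{\mathbf c}=B_{\mathbf c}B_{\mathbf c}^\top/n$. Write the sample values of $u_G$ as $\mathbf a_{\mathbf c}+s\,\mathbf e_{\mathbf c}$. The density of the data with respect to $\bar P^n$ is proportional to
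$$\prod_G\det(I+tS_{\mathbf c})^{-1/2}\exp\Big\{-\tfrac12\alpha_G^2(\mathbf a_{\mathbf c}+s\mathbf e_{\mathbf c})^\top(I+tS_{\mathbf c})^{-1}(\mathbf a_{\mathbf c}+s\mathbf e_{\mathbf c})\Big\}.$$
Combine the two signs $s$ for each $\mathbf c$. The product becomes a function free of $\delta$, multiplied by $e^{\delta D}$, where
$$D=2\sum_{\mathbf c}A_k\,\mathbf a_{\mathbf c}^\top(I+tS_{\mathbf c})^{-1}\mathbf e_{\mathbf c}.$$
Consequently, for $|\delta|<1$ and each statistic $T$ considered below,
$$\frac{\partial}{\partial\delta}\mathbb E_\delta T=\operatorname{Cov}_\delta(T,D).\tag{4}$$

**Step 3: The sufficient statistic.** The matrix $S_{\mathbf c}$ joins observations with labels $c_l$ and $c_{l'}$ only if $|l-l'|\le1$. When $|l-l'|=1$, the entry is $\tilde x_i^\top\tilde x_{i'}/n$. The vectors $\mathbf a_{\mathbf c}$ and $\mathbf e_{\mathbf c}$ are supported on the labels $c_1$ and $c_k$. Hence $\mathbf a_{\mathbf c}^\top S_{\mathbf c}^m\mathbf e_{\mathbf c}=0$ for $m<k-1$. Summing over the sequences of length $k$,
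$$\sum_{\mathbf c}\mathbf a_{\mathbf c}^\top S_{\mathbf c}^{k-1}\mathbf e_{\mathbf c}=n^{1-k}(n)_k\,\mathbb U[\omega_k\chi_k].$$
Now use $(I+tS)^{-1}=\sum_{m<k}(-tS)^m+(-tS)^k(I+tS)^{-1}$. By the choice of $A_k$,
$$\frac D\lambda=\sqrt n\,Y+t\sqrt n\sum_{\mathbf c}(-1)^k\binom Jk\frac{n^{k-1}}{(n)_k}\,\mathbf a_{\mathbf c}^\top S_{\mathbf c}^k(I+tS_{\mathbf c})^{-1}\mathbf e_{\mathbf c}.$$
The density of $\bar Q_{\xi,\delta}$ is at most $M$, so Lemma 6 applies for every $\xi$. It gives
$$\operatorname{Var}(D/\lambda-\sqrt n\,Y\mid\xi)\le C_{J,M}t^2 .\tag{5}$$
We take $t$ so small that the right side is at most $\nu^2$. The choice of $t$ does not depend on $\lambda$.

**Step 4: Mixing adds little variance.** We claim that, for every square-integrable statistic $T$,
$$\operatorname{Var}_\delta\big(\mathbb E[T\mid\xi]\big)\le\nu\,\mathbb E_\delta\operatorname{Var}(T\mid\xi).\tag{6}$$
Let $v=(v_G)$ be a unit vector, and let $\nabla$ be the gradient in $\xi$. By Cauchy–Schwarz, $(v^\top\nabla\mathcal E)^2\le2\mathcal E\sum_G(b_G^\top v_G)^2$. We also have $2\mathcal Ee^{-\mathcal E}\le1$, $Z\ge1/M$ and $\mathbb E_{\bar P}(b_G^\top v_G)^2\le2|v_G|^2$. Thus $\operatorname{Cov}(\nabla\mathcal E\mid\xi)\preceq2MI$.

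The Hessian of $-\log Z$ is $\mathbb E[\nabla^2\mathcal E\mid\xi]-\operatorname{Cov}(\nabla\mathcal E\mid\xi)\succeq-2MI$. So the negative log density of $\Pi_\delta$ has Hessian at least $n(1/t-2M)I\succeq nI/(2t)$.

The inequality of Brascamp and Lieb (1976) states that a density $e^{-\Phi}$ with $\nabla^2\Phi\succeq\kappa I$ satisfies $\operatorname{Var}f\le\kappa^{-1}\mathbb E|\nabla f|^2$. Apply it to $f(\xi)=\mathbb E[T\mid\xi]$. Here $\nabla f=-\operatorname{Cov}(T,\sum_i\nabla\mathcal E_i\mid\xi)$, so $|\nabla f|^2\le2Mn\operatorname{Var}(T\mid\xi)$. Since $4Mt\le\nu$, we obtain (6).

Lemma 5, (5) and (6) now give, for large $n$ and uniformly in $\delta$,
$$n\operatorname{Var}_\delta\hat\theta=\sigma_n^2+O(\nu),\qquad\operatorname{Var}_\delta(D/\lambda-\sqrt n\,\hat\theta)=O(\nu^2).$$
The implied constants depend only on $K$ and $\rho$. Put $m_\delta=\mathbb E_\delta\hat\theta$. By (4),
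$$\operatorname{Var}_\delta D=\lambda^2\{\sigma_n^2+O(\nu)\},\qquad\sqrt n\,(m_{1/2}-m_{-1/2})=\lambda\{\sigma_n^2+O(\nu)\}.\tag{7}$$

**Step 5: Proof of (a).** Let $T$ have normalized risk at most $R\le\sigma_n^2$ on $\mathcal N_\eta$. The target is bounded on $\mathcal N_{\eta_0}$, so we may clip $T$ to a bounded interval without raising its risk there.

For good $\xi$, the $z_i$ are i.i.d. from a law in $\mathcal N_{\eta_0}$. Hence (6) and the bias bound for $\hat\theta$ give
$$n\operatorname{Var}_\delta T\le(1+\nu)R+o(1),\qquad\sqrt n\,|\mathbb E_\delta T-m_\delta|\le\sqrt R+o(1).$$
Integrate (4) over $[-1/2,1/2]$, apply Cauchy–Schwarz, and compare with (7). This gives
$$\sigma_n^2-C\nu\le\sqrt{(1+\nu)R\,(\sigma_n^2+C\nu)}+\frac{2\sqrt R}\lambda+o(1).$$
Let $n\to\infty$, then $\lambda\to\infty$, and then $\nu\to0$. We obtain $\liminf\{R_n(\eta)-\sigma_n^2\}\ge0$.

**Step 6: Proof of (b).** Take $\lambda=1/\sigma_n$, which is bounded, and take $\nu$ small. The Kullback–Leibler divergence between the mixtures at $\delta=\pm1/2$ is at most $\frac12\sup_\delta\operatorname{Var}_\delta D$. By (7) and Pinsker's inequality, their total variation distance is at most $0.51$. Also $m_{1/2}-m_{-1/2}\ge0.9\,\sigma_n/\sqrt n$.

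Apply (6) to $\hat\theta$, and use its bias bound. With prior probability at least $0.99$, $\xi$ is good and the target lies within $0.1\,\sigma_n/\sqrt n$ of $m_\delta$. On this event, an estimate with error below $\sigma_n/(3\sqrt n)$ identifies the sign of $\delta$, by the nearer of $m_{\pm1/2}$. Every test of that sign has average error at least $0.245$. So the worst-case probability in (b) is at least $0.235$. ∎

### 4.3 Proof of Theorem 2

Part (a) follows from Theorem 1(a).

For (b), let $\varphi$ be a unit top eigenfunction of $\mathcal H$. The kernel is nonnegative, so we may take $\varphi\ge0$. By Cauchy–Schwarz and (A),
$$p_*\varphi=\mathcal H\varphi\le C|\tilde x|^2=C\,\mathcal H1 .$$
Also $\mathcal H\varepsilon^2\ge K^{-1}\mathcal H1$, since the kernel depends only on the covariates. Hence $\mathcal H^j\varepsilon^2\ge c\,p_*^j\varphi$ for all $j\ge1$.

Let $a_l$ be the $l$-th coordinate of $\Gamma^{-1}x$. Then
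$$\sum_l\langle a_l^2,\varphi\rangle\ge c\,\langle\mathcal H1,\varphi\rangle\ge c\,p_*\ge c\,p .$$
So some coordinate $l$ has $\langle a_l^2,\varphi\rangle\ge c$. For this coordinate and every sample size $n'>p_*$,
$$\sigma_{n'}^2\ge c\sum_{j\ge1}(p_*/n')^j ,$$
where $c$ depends only on $K$.

Fix $\rho<1$ and take $n'=\lceil p_*/\rho\rceil$. Then $n\le n'=O(n)$ for large $n$, and $\sigma_{n'}^2\ge c\rho/(1-\rho)-o(1)$. An estimator that uses $n$ observations is also an estimator for sample size $n'$. So Theorem 1(b) applies at $n'$. For $\rho$ close enough to one, $\sigma_{n'}/(3\sqrt{n'})\ge B/\sqrt n$ for large $n$, which proves the claim. ∎

## 5 Discussion and Future Work

In proportional dimension, one operator determines both the optimal variance of model-robust regression and the point at which root-$n$ inference ends. The cost of allowing nonlinearity depends on the fourth moments of the design, and it can be infinite while least squares is still well conditioned.

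Several questions remain. Our estimator needs bounds on $K$ and $\rho$, and its polynomial running time has a large exponent. A practical estimator with variance (1) would be valuable. Condition (A) excludes designs with many rare dummy variables, such as short panels with fixed effects. Finally, we have not determined the minimax rate when $p_*\ge n$, or whether (B) can be dropped from the lower bound.

## Appendix A: Proofs

### A.1 Proof of Lemma 1

By (A), $\|v^\top\tilde x\|_8\le C|v|$ for complex $v$. By Minkowski's inequality, $\||\tilde x|\|_8\le C\sqrt n$.

Integrate the variables one at a time, using Hölder's inequality. When the first endpoint of a link is integrated, the link is replaced by $C|\tilde x_l|$, where $l$ is its other endpoint. This factor costs $C\sqrt n$ when $z_l$ is integrated. A double link costs at most $Cn$ in total. No index ever carries more than eight factors, so the first bound follows.

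For the second bound, condition on all variables except the $2\tau$ endpoints. The expectation factorizes into $\tau$ terms of the form
$$\mathbb E[f(z_i)\tilde x_i]^\top G\;\mathbb E[g(z_l)\tilde x_l],$$
where each of $f,g$ is a product of at most three other factors. Since $\tilde x$ is isotropic, Bessel's inequality bounds this term by $\|f\|_2\|g\|_2$. Bound these norms by Hölder's inequality and continue as before. The $\tau$ selected links then cost nothing. ∎

### A.2 Proof of Lemma 2

We have $\|M_f\|_{\rm Fr}^2=\langle f,\mathcal Hf\rangle\le p_*\|f\|_2^2$. The operator with kernel $|\tilde x^\top G\tilde x'|^2$ has bilinear form $\operatorname{tr}(M_fGM_gG^*)$, so its norm is at most $p_*$. By the AM–GM inequality, the same bound holds when the kernel is the absolute value of a product of two links.

Number the variables consecutively along the chains of $F$, and fix $\pi$. Each index carries four factors of $F\overline{F^\pi}$. Call a pair of indices *double* if both $F$ and $F^\pi$ link it, and *single* if exactly one does.

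The double pairs partition $[j]$ into paths, which we call *strips*; an isolated index counts as a strip. If there are $q$ strips, then there are $j-q$ double pairs and $2(q-m)$ single pairs. In particular, $q=m$ exactly when $F$ and $F^\pi$ link the same pairs.

*Contracting the strips.* In a strip with $k\ge3$ indices, the interior variables occur in no other factor. Integrate them out, and let $z,z'$ be the two ends. Each outer double pair, as a function of its interior variable, has $L^2$ norm at most $C|\tilde x|^2$ or $C|\tilde x'|^2$. Between these two functions stand $k-3$ operators of norm at most $p_*$. So the result is bounded by $Cp_*^{k-3}|\tilde x|^2|\tilde x'|^2$. It is therefore $C(\rho n)^{k-3}n$ times a double link.

*Selecting single pairs.* The remaining product has $O(q)$ factors, and each index has at most four neighbors. No single pair joins the two ends of a strip, because that would create a cycle in $F$ or in $F^\pi$.

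Select single pairs greedily. After each choice, discard the single pairs that touch its endpoints or their neighbors; there are at most $24$ others. We obtain $\tau\ge2(q-m)/25$ links to which Lemma 1 applies. Hence
$$|\mathbb EF\overline{F^\pi}|\le C^q\rho^j\,n^{\,j-m-(q-m)/25}.$$

*Counting.* Each strip is an interval of $[j]$, and $\pi$ is determined by the intervals, their order and their directions. So at most $\binom{j-1}{q-1}q!\,2^q\le(2j)^q$ permutations have $q$ strips. Summing over $q\ge m$, and over $q>m$, gives the two bounds on the sums.

Finally, the map $F\mapsto F^\circ$ is an orthogonal projection that commutes with symmetrization. Writing $F_{\rm sym}$ for the symmetrized kernel,
$$\mathbb E|\mathbb U[F^\circ]|^2=\binom nj^{-1}\|F_{\rm sym}^\circ\|_2^2\le\binom nj^{-1}\|F_{\rm sym}\|_2^2=\frac1{(n)_j}\sum_\pi\mathbb EF\overline{F^\pi}.$$
Since $(n)_j\ge n^j/2$, the variance bound follows. ∎

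### A.3 Proof of Lemma 3

Replace $x$ by $x/K$ and $w$ by $w/K$. This leaves $\theta$, $a$, $\tilde x$ and $h$ unchanged. The step size becomes one, and the spectrum of $\Gamma$ lies in $[\lambda_0,1]$, where $\lambda_0=K^{-3}$. The recursion gives
$$b_L-\beta=-(I-x_Lx_L^\top)\cdots(I-x_1x_1^\top)\beta+\sum_{m=1}^L(I-x_Lx_L^\top)\cdots(I-x_{m+1}x_{m+1}^\top)\,x_m\varepsilon_m .$$
Under $\mathbb U$, the names of the indices are irrelevant. Interpret $\zeta^k$ as a product of $k$ matrices $x_ix_i^\top$ with distinct indices. The two terms then correspond to the polynomials
$$f_L(\zeta)=(1-\zeta)^L,\qquad\sum_{m<L}(1-\zeta)^m=\frac{1-f_L(\zeta)}\zeta .$$

Write $x_ix_i^\top=\Gamma+E_i$ and $R=(\zeta I-\Gamma)^{-1}$. For any polynomial $f$, the part of degree $j$ in the matrices $E_i$ has the same U-statistic as
$$\frac1{2\pi\mathrm i}\oint f(\zeta)\,RE_1R\cdots E_jR\,d\zeta,$$
where the contour encloses the spectrum of $\Gamma$. For a monomial this follows by expanding $R$ in powers of $1/\zeta$, and it extends by linearity.

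Take the contour $|\zeta-1|=1-\kappa$. Here $0<\kappa<\lambda_0/2$ is so small that $(1-\kappa/\lambda_0)^{-2}\le\rho_1/\rho$. The contour excludes zero. The residue at zero shows that the term $1/\zeta$ contributes
$$(-1)^{j-1}w^\top\Gamma^{-1}E_1\Gamma^{-1}\cdots E_{j-1}\Gamma^{-1}x_j\varepsilon_j=k_j$$
at order $j$. The remaining terms are $\mu-\theta=-w^\top f_L(\Gamma)\beta$ and
$$r_j=-\frac1{2\pi\mathrm i}\oint f_L(\zeta)\big\{w^\top RE_1\cdots E_jR\beta+\zeta^{-1}w^\top RE_1\cdots E_{j-1}Rx_j\varepsilon_j\big\}\,d\zeta .$$

Each term in braces has the form $F^\circ$, where $F$ is obtained by replacing $E_i$ with $x_ix_i^\top$. The end functions of $F$ have bounded $L^8$ norms, and its links are $\tilde x_i^\top\Gamma R\,\tilde x_{i+1}$. On the contour,
$$\|\Gamma R\|\le\max_{u\in[\lambda_0,1]}\frac u{u-\kappa}\le(\rho_1/\rho)^{1/2},\qquad|f_L(\zeta)|=(1-\kappa)^L .$$
Choose $C_0$ so that $(1-\kappa)^L\le n^{-2}$. This also bounds $\|f_L(\Gamma)\|$. The expansion is algebraic, so it holds for every set of at least $L$ observations. ∎

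### A.4 Proof of Lemma 4

(a) By degeneracy, $\mathbb E\,\mathbb U[k_j]^2=(n)_j^{-1}\sum_\pi\mathbb Ek_jk_j^\pi$. Expand both kernels by (2). A term that contains a shortened chain has at most $2j-3$ links, so it is $O(n^{j-3/2})$ by Lemma 1.

For the full chains, Lemma 2 leaves only the identity and, if $j\ge2$, the reversal. These give $\langle a^2,\mathcal H^{j-1}\varepsilon^2\rangle$ and $\langle a\varepsilon,\mathcal H^{j-1}a\varepsilon\rangle$, respectively.

(b) Put $N=j_1+\dots+j_4$. By degeneracy, the expectation vanishes unless every index lies in at least two tuples. So the number $m$ of distinct indices is at most $N/2$. There are $O(n^m)$ quadruples with $m$ indices. After expansion by (2), each term has at most $N-4$ links. By Lemma 1, their normalized contribution is $O(n^{m-N/2})$.

It remains to consider $m=N/2$, where each index lies in exactly two tuples. Terms with a shortened chain gain a factor $n^{-1/2}$.

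In the term with four full chains, some pair is linked only once. Otherwise, adjacent indices of any tuple would be shared with the same other tuple. The four tuples would then split into two pairs, contrary to connectedness. Lemma 1 with $\tau=1$ therefore gains a factor $n^{-1/2}$ here too.

(c) Two summands have zero covariance unless their four tuples are connected. The fourth-moment terms are covered by (b).

The products of means vanish unless $j=l$ and, in each summand, the two tuples contain the same indices. There are $O(n^{2j-1})$ such connected quadruples, and each mean is $O(n^{j-1})$ by Lemma 1. Their normalized total is $O(1/n)$. ∎

### A.5 Proof of Lemma 5

**A covariance bound.** Let $F,F'$ be chains of lengths at most $J$ that share exactly $m\ge1$ indices. Let $f_i(z_i)$ be weights bounded by $2$, one for each index. We claim that
$$\Big|\mathbb E\,FF'\prod_if_i\Big|\le C_J\,n^{m-1}\min_i\|f_i\|_2,\qquad\Big|\mathbb E\,F\prod_if_i\Big|\le C_J\min_i\|f_i\|_2,\tag{8}$$
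where the second product and minimum run over the indices of $F$.

Integrate out an index that belongs to only one chain. This merges two links into one, or turns a link and an end function into a new end function. By (A), the new norm is at most $C\|f_i\|_2$. Repeating this step leaves two chains on $m$ indices, with $2m-2$ links. Treat each remaining $|f_i|$ as four factors $|f_i|^{1/4}$ and apply Lemma 1. This proves the first bound. For the second, integrate out all indices but one and use Hölder's inequality.

A fraction $O(n^{-m})$ of pairs of tuples share exactly $m$ indices. So (8) shows that $n\operatorname{Cov}(\mathbb U[F],\mathbb U[F'])$ is at most $C_J$ in absolute value, under any law whose density with respect to $P$ is at most $2$.

**Changing the law.** Let $\eta_0\le1$ and $dQ/dP=1+g$. Then $-1\le g\le\eta_0$ and $\mathbb Eg=0$, so $\|g\|_2\le\sqrt{2\eta_0}$. By (A), for small $\eta_0$,
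$$\|\Gamma_Q-\Gamma\|+|\beta(Q)-\beta|\le C\sqrt{\eta_0}.$$
The variational formula for $p_*$ gives $p_*(Q)\le(1+C\sqrt{\eta_0})\,p_*$. Hence $Q\in\mathcal P_n(2K,\rho_1)$.

Let $Y_J=\sum_{j\le J}\mathbb U[k_j]$, and let $Y_J^Q$ be its analogue built from $Q$. We make four comparisons.

1. By Lemma 3 and (3), applied under $Q$, $n\operatorname{Var}_Q(\hat\theta-Y_J^Q)$ is as small as we wish for large $J$ and $n$, uniformly in $Q$.

2. The end functions and link matrices built from $Q$ differ from those built from $P$ by $O(\sqrt{\eta_0})$ in norm. Replacing them one at a time gives $n\operatorname{Var}_Q(Y_J^Q-Y_J)\le C_J\eta_0$.

3. Replace the weights $1+g$ by $1$, one index at a time. Then (8) gives $n|\operatorname{Var}_QY_J-\operatorname{Var}_PY_J|\le C_J\sqrt{\eta_0}$. By Lemma 4(a), $n\operatorname{Var}_PY_J=\sigma_n^2+O(\rho^J)+o(1)$.

4. The difference $Y_J-Y$ is a linear combination of the statistics $\mathbb U[(1-\omega_k)\chi_k]$. Write its moments as expectations under $\bar P$, weighted by $d\bar Q/d\bar P\le2$. Condition on the labels and apply (8). Since $\omega_k=0$ has probability at most $k^2/M$ under $\bar P$, we get $n\operatorname{Var}_{\bar Q}(Y_J-Y)\le C_J/M$.

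Choose $J$ large, then $M$ large and $\eta_0$ small. Both claims follow from the triangle inequality for standard deviations. ∎

### A.6 Proof of Lemma 6

Put $\Sigma=B^\top B/n$, $\mu_a=B^\top\mathbf a/n$ and $\mu_e=B^\top\mathbf e/n$. The statistic equals
$$V=n\,\mu_a^\top\Sigma^{k-1}(I+t\Sigma)^{-1}\mu_e .$$
Let a superscript $0$ denote the same quantities with the first observation set to zero. The Efron–Stein (1981) inequality gives $\operatorname{Var}V\le n\,\mathbb E(V-V^0)^2$.

Write $b=b_1$ and $R^0=(I+t\Sigma^0)^{-1}$. Then
$$\mu_a=\mu_a^0+\frac{ba_1}n,\qquad\mu_e=\mu_e^0+\frac{be_1}n,\qquad\Sigma=\Sigma^0+\frac{bb^\top}n .$$
By the Sherman–Morrison formula, $(I+t\Sigma)^{-1}=R^0-\vartheta R^0bb^\top R^0/n$ for a scalar $\vartheta\in[0,1]$.

After substitution, $V-V^0$ is a sum of boundedly many terms. Up to a sign and a factor $\vartheta$, each is a product of:

- a left factor $a_1$ or $b^\top N\mu_a^0$;
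- at most $k+1$ factors $b^\top Nb/n$;
- a right factor $e_1$ or $b^\top N\mu_e^0$.

Each $N$ is a product of copies of $\Sigma^0$ and $R^0$, so it is independent of the first observation. The variable $|b|^2/n$ has bounded moments of all orders. By Hölder's inequality, the conditional $L^2$ norm of each term is at most
$$C_{k,K'}(1+\|\Sigma^0\|)^k(1+|\mu_a^0|)(1+|\mu_e^0|).$$

We have $|\mu_a^0|^2\le\|\Sigma^0\|\,|\mathbf a|^2/n$, and $|\mathbf a|^2/n$ is bounded in $L^4$. The same holds for $\mathbf e$. For independent sub-Gaussian rows of dimension $O(n)$, the norm $\|\Sigma^0\|$ has bounded moments of all orders (Vershynin, 2012, Theorem 5.39 and Remark 5.40). Hence $\mathbb E(V-V^0)^2\le C_{k,K'}$. ∎

### A.7 Proof of Theorem 3(c)

We use color coding (Alon et al., 1995), which Hopkins and Steurer (2017) applied to similar statistics.

Draw $2L$ disjoint random batches, each of size $m=\lfloor n/(2L)\rfloor$. Let $\bar\Gamma_c$ and $\bar g_c$ be the averages of $xx^\top$ and $xy$ over batch $c$. Set $b_\varnothing=0$, and for $S\subset[2L]$ with $1\le|S|\le L$, set
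$$b_S=\frac1{|S|}\sum_{c\in S}\big\{b_{S\setminus c}+K^{-2}(\bar g_c-\bar\Gamma_cb_{S\setminus c})\big\}.$$
This takes $4^Ln^{O(1)}$ operations.

Average $w^\top b_S$, and also $(w^\top b_S)(w^\top b_{S^c})$, over the sets with $|S|=L$. The results are the averages of $h$ and $h\otimes h$ over all tuples whose indices lie in distinct batches. Their conditional means given the data are $\mathbb U[h]$ and $\mathbb U[h\otimes h]$.

Given the batches, the Hoeffding component of order $j$ of either statistic is an equally weighted average over $\binom{2L}jm^j$ sets, in place of $\binom nj$ sets. Its variance is therefore larger by the factor
$$\binom nj\Big/\Big\{\binom{2L}jm^j\Big\}\le2e^{2L}.$$
The complete U-statistics have bounded variances, by (3) and Lemma 3. So averaging over $\lceil n^3e^{2L}\rceil$ independent draws of the batches leaves errors of order $O_P(n^{-3/2})$. Since $L=O(\log n)$, the total cost is polynomial in $n$. ∎
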